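\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\EE}{\mathbb{E}}

\title{The Ramanujan bound for weighted graphs in every degree $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the weighted Alon--Boppana conjecture of Batson, Spielman and Srivastava for every real average degree $d\geq 3$, and show that all extremal sequences converge to the $d$-regular tree.
\end{abstract}

\maketitle

\section*{AI usage statement}
The proofs and the text of this note were produced by an AI system and have not been checked by a person. The decimal constants were evaluated without software. Each can be confirmed on a calculator.

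\section{Introduction}

In their paper on spectral sparsifiers \cite{BSS}, Batson, Spielman and Srivastava predict that neither edge weights nor irregular degrees allow a sparse graph to approximate the complete graph better than a Ramanujan graph does. The same question is known as Spielman's eigenratio conjecture \cite{MTWZ}.

\begin{conj}[Weighted Alon--Boppana conjecture]\label{conj:bss}
Fix $d$. Every weighted graph with $n$ vertices and average degree $d$ satisfies
\[
\frac{\lambda_2}{\lambda_n}\leq \frac{d-2\sqrt{d-1}}{d+2\sqrt{d-1}}+o(1)\qquad\text{as } n\to\infty .
\]
\end{conj}

Here the weights $w_{uv}>0$ are arbitrary, and the degree of a vertex is its number of neighbors. The numbers $0=\lambda_1\leq\dots\leq\lambda_n$ are the eigenvalues of the Laplacian $Lf(v)=\sum_{u\sim v}w_{uv}(f(v)-f(u))$. For regular graphs with equal weights the statement is a form of the Alon--Boppana theorem \cite{Nilli}.

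For large $d$ the conjectured lower bound on $\lambda_n/\lambda_2$ is $1+4/\sqrt d+O(1/d)$, while the bound proved in \cite{BSS} is $1+2/\sqrt d-o(1)$. The constant $4$ was obtained by Srivastava--Trevisan \cite{ST} for graphs of large girth. Chen--Shi--Trevisan \cite{CST} obtained it for graphs with few short odd cycles or with constant weighted degree (see also \cite{PS}), and they list the general case as an open problem. In the other direction, Ma--Tang--Wang--Zheng \cite{MTWZ} found counterexamples to Conjecture~\ref{conj:bss} for certain $d>2$, so some restriction on $d$ is needed.

We show that $d\geq 3$ is enough, with the exact constant and no other hypothesis. This range contains every degree in which regular expanders exist. We also describe the extremal graphs.

\begin{theo}\label{theo:main}
For each real $d\geq 3$ there is a constant $C_d$ such that every connected weighted graph with $n\geq 3$ vertices and average degree at most $d$ satisfies
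\begin{equation}\label{eq:main}
\frac{\lambda_2}{\lambda_n}\leq \frac{d-2\sqrt{d-1}}{d+2\sqrt{d-1}}+\frac{C_d}{\sqrt{\log n}} .
\end{equation}
\end{theo}

\begin{theo}\label{theo:rigid}
Let $d\geq 3$. Consider a sequence of connected weighted graphs of average degree at most $d$, along which $n\to\infty$ and
\[
\frac{\lambda_2}{\lambda_n}\to \frac{d-2\sqrt{d-1}}{d+2\sqrt{d-1}} .
\]
Then $\sum_v|\deg v-d|=o(n)$, and for each $k$ the cycles of length at most $k$ can be destroyed by deleting $o(n)$ edges. In particular $d$ is an integer, and the underlying graphs converge locally to the $d$-regular tree.
\end{theo}

For integer $d$, random regular graphs show that the leading term in \eqref{eq:main} is sharp \cite{Friedman}. For every other $d>3$, Theorem~\ref{theo:rigid} shows that it can be lowered. We do not determine which $d\in(2,3)$ satisfy the conjecture. Inequality \eqref{eq:leaf} below fails as soon as $d<3$.

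\subsection{Outline of proof strategy}
The argument shares the idea of averaging against an invariant measure with the proof of the generalized Geroch conjecture for surfaces by Chodosh--Vikman \cite{CV}. They average over base points with the invariant measure of a time-changed flow, use reversibility to read each segment from both ends, and finish with a pointwise AM-GM inequality.

We use the random walk with jump rates $w_{uv}$. It is the time change of the discrete walk for which counting measure is invariant. Let $K$ be the law of this walk, started at a root $o$ and stopped at a long exponential time. By reversibility, the endpoint is uniform when the root is. Reading each edge from both ends, we find that the factor by which $K$ drops on arrival at a vertex has mean at most $d-1+o(1)$.

We then build two multiples $X$ and $Y$ of $\sqrt K$. After a ground state transform, $X$ has at least as much energy as $Y$ on every edge, whatever its weight. An inequality of AM-GM type at each vertex shows that, on average over $o$, the ratio of $\|X\|^2$ to $\|Y\|^2$ is at most the Ramanujan ratio.

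On a tree, $X$ simply alternates in sign. Odd cycles obstruct this, so we let $X$ be vector valued. For small $d$, its direction at a vertex is chosen to point away from the directions at the neighbors with larger $K$. For large $d$, it rotates at constant speed with $\log K$. In between we use both devices.

\begin{rema}
Pairs of test functions that differ by alternating signs are standard in proofs of the Alon--Boppana theorem. Square roots of walk probabilities from a random root are used in \cite{ST}, and a related use of the Poisson kernel appears in \cite{GMM}. Stationary walks were applied to the average degree in \cite{AHL}. The ground state transform is classical, and the twist $K^{1/2+i\theta}$ is borrowed from the principal series on trees \cite{FN}.
\end{rema}

\section{Proofs of Theorem~\ref{theo:main} and Theorem~\ref{theo:rigid}}

Throughout, we write
\[
q=d-1,\qquad p=\sqrt q,\qquad a=(p-1)^2,\qquad b=(p+1)^2,\qquad c=\frac{2pq}{q-1},
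\]
so that the Ramanujan ratio is $a/b$. Let $\bar d\leq d$ be the average degree and put $\varepsilon=(\log n)^{-1/2}<1$. We scale the weights so that $\lambda_n=1$. All weighted degrees are then at most $1$. For both theorems we may assume $\lambda_2\geq a/(2b)$. Implied constants depend only on $d$.

\subsection{The random walk and the invariant measure}
For a vertex $o$, let $K=K_o$ solve
\begin{equation}\label{eq:K}
(L+\varepsilon)K=\varepsilon\mathbf 1_o .
\end{equation}
Then $K>0$, $\sum_vK(v)=1$ and $K_o(v)=K_v(o)$. So $\nu(o,v)=K_o(v)/n$ is a probability measure on pairs, and both of its marginals are uniform. We write $\EE$ for the expectation with respect to $\nu$.

For fixed $o$, list the vertices in decreasing order of $K$, breaking ties arbitrarily. The \emph{parents} of $v$ are its neighbors that come earlier in the list. If $v\neq o$ then $LK(v)<0$, so $v$ has a parent with strictly larger $K$. In particular $o$ comes first. For $v\neq o$ and a parent $u$ of $v$, define
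\[
r_{uv}=\sqrt{K(u)/K(v)}\geq 1,\qquad B(v)=\sum_{u\text{ parent of }v}(r_{uv}^2+1)\;-\;1 .
\]
We also set $B(o)=q$.

\begin{lemm}\label{lemm:average}
We have $\nu(v=o)=O(\varepsilon)$ and
\[
\EE B=\bar d-1+O(\varepsilon),\qquad \frac1{n^2}\sum_o\Big(\sum_v\sqrt{K_o(v)}\Big)^2=O(\varepsilon).
\]
\end{lemm}

\begin{proof}
First, $\nu(v=o)=\frac1n\sum_i\varepsilon/(\lambda_i+\varepsilon)\leq 1/n+\varepsilon/\lambda_2$. Next, each edge has exactly one later endpoint, so
\[
\sum_{v\neq o}K(v)(B(v)+1)=\sum_{uv}(K(u)+K(v))=\sum_vK(v)\deg v .
\]
The right side averages to $\bar d$ over $o$, which gives the formula for $\EE B$.

By \eqref{eq:K}, $K(u)/K(v)\leq 2/w_{uv}$ on each edge, and $K(o)\geq\varepsilon/(1+\varepsilon)$. Let $\mathcal H=-\sum K\log K$. Pairing \eqref{eq:K} with $\log K$ and using $w\log(2/w)\leq 1$ gives
\[
\varepsilon(\log K(o)+\mathcal H)=\sum_{uv}w_{uv}(K(u)-K(v))\log\frac{K(u)}{K(v)}\leq\sum_vK(v)\deg v .
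\]
So the average of $\mathcal H$ over $o$ is at most $(d+1)/\varepsilon$. At most $\sqrt n$ vertices have $K\geq n^{-1/2}$, and the others have total mass at most $2\mathcal H/\log n$. Cauchy-Schwarz on these two sets yields
\[
\frac1n\Big(\sum_v\sqrt{K(v)}\Big)^2\leq \frac2{\sqrt n}+\frac{4\mathcal H}{\log n},
\]
and the last claim follows.
\end{proof}

\subsection{The test functions}
Most of the work lies in the following statement, in which the weights no longer appear.

\begin{prop}\label{prop:test}
For each root $o$ there are numbers $y_v\in[1,3]$ and Euclidean vectors $x_v$ with $|x_v|=O(1)$ such that the following hold.
\begin{enumerate}
\item[(i)] If $u$ is a parent of $v$, then $|x_v-x_u/r_{uv}|\geq|y_v-y_u/r_{uv}|$.
\item[(ii)] The defect $D(v)=B(v)-q-\frac c4(b|x_v|^2-ay_v^2)$ is nonnegative.
\item[(iii)] For each $\eta>0$ there is $\eta'=\eta'(d,\eta)>0$ with this property: if $v\neq o$ and $D(v)<\eta'$, then $v$ has exactly one parent, and $B(v)$ is within $\eta$ of $q$ or of $1$.
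\end{enumerate}
\end{prop}

We will take
\[
y_v=P_v+Q_v,\qquad x_v=(P_v-Q_v)e_v+2\sqrt{N_v}\,f_v ,
\]
where $0\leq Q_v\leq 1\leq P_v\leq 2$ and $0\leq N_v=O(1)$. The $e_v$ are unit vectors. The $f_v$ are orthonormal and orthogonal to every $e_u$. At the root we take $(P,Q,N)=(1,1/p,0)$.

When we consider a vertex $v$ with a parent $u$, plain letters refer to $v$ and primed letters to $u$. We abbreviate $r=r_{uv}$ and $\sigma=\frac14|e_u-e_v|^2$. Expanding the squares shows that (i) is equivalent to
\begin{equation}\label{eq:edge}
\sigma(P-Q)(P'-Q')-(rP-P')(Q-Q'/r)+rN+N'/r\geq 0,
\end{equation}
and that
\begin{equation}\label{eq:defect}
D=B-q-c\big[(pP-Q)(P-pQ)+bN\big].
\end{equation}
In particular $D(o)=0$.

If $P\geq P'$ and $Q\leq 1/r$, then $0\leq rP-P'\leq rP-1$ and $Q-Q'/r\leq Q(P'-Q')$. In that case \eqref{eq:edge} follows from the simpler inequality
\begin{equation}\label{eq:simple}
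\sigma(P-Q)\geq(rP-1)Q .
\end{equation}

The next lemma lets us choose directions one vertex at a time.

\begin{lemm}\label{lemm:direction}
Let $g_1,\dots,g_k$ be unit vectors. Let $W_1,\dots,W_k\in[0,1]$ satisfy $W_i+W_j\leq 1$ for $i\neq j$. After adding one dimension, there is a unit vector $g$ with $\frac14|g-g_i|^2\geq W_i$ for all $i$.
\end{lemm}

\begin{proof}
Say $W_1$ is the largest, and let $m=\max\{W_1,\frac12\}$. Take $-(2m-1)g_1$ and complete it to a unit vector $g$ in the new direction. Then $\frac14|g-g_1|^2=m$, and $\frac14|g-g_i|^2\geq 1-m\geq W_i$ for $i\neq1$.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:test} for $2\leq q\leq 7$}
Here $N=0$. Let $\mu=(q+1)/(2p)$ if $q<2.1$, and let $\mu=1$ otherwise. Define $\varphi(R)=c(p-1/R)(1-p/R)$. With $\tau=p/R$ we have
\begin{equation}\label{eq:amgm}
R^2-q-\varphi(R)=q(1-\tau)^2\Big(\frac{1+2\tau}{\tau^2}-\frac2{q-1}\Big).
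\end{equation}
The last factor is positive for all $R\geq\mu$. Indeed, it increases with $R$. At $R=\mu$ its positivity amounts to $(q^2-1)(5q+1)>8q^2$ when $2\leq q<2.1$, and to $(1+2p)(q-1)>2q$ when $q\geq 2.1$. Both hold.

\subsubsection*{One parent} In this case $B=r^2$. We take
\[
e_v=-e_u,\qquad Q=1/r,\qquad P=\max\{1,\mu/r\}.
\]
Since $\sigma=1$, the left side of \eqref{eq:edge} equals $(P'-rQ)(P-Q'/r)\geq0$. If $r\geq\mu$, then $D$ is the quantity \eqref{eq:amgm} with $R=r$. If $r<\mu$, then AM-GM and $q\geq2$ give
\begin{equation}\label{eq:leaf}
D=r^2+\frac{q(q-1)}{2r^2}-q\geq\sqrt{2q(q-1)}-q\geq0 .
\end{equation}
Thus $D$ is a continuous nonnegative function of $r\in[1,\infty)$ that tends to infinity. It vanishes only at $r=p$ and, when $q=2$, at $r=1$.

\subsubsection*{Several parents} Let $s\geq2$ be the sum of the two largest ratios $r_{uv}$, so that $B\geq s^2/2+1$. We take
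\[
R=\mu s-1,\qquad P=\mu,\qquad Q=\mu/R .
\]
Then $P\geq P'$ and $Q\leq1/r$ for every parent, and \eqref{eq:simple} reads $\sigma\geq(\mu r-1)/(\mu s-2)$. Any two of these lower bounds add up to at most $1$, so Lemma~\ref{lemm:direction} provides $e_v$. It remains to bound
\[
D\geq s^2/2+1-q-\mu^2\varphi(R)
\]
below by a positive constant.

Suppose $q<2.1$. Then $\mu\leq1.07$ and $\mu^2cq/4\leq3.33$. Since $0<(pR-1)/R^2\leq q/4$,
\[
D\geq s^2/2-1.1-3.33\max\{0,\,1.07s-2.41\}\geq 0.5 .
\]

Suppose $q\geq2.1$, so that $s=R+1$. For $1\leq R\leq3$ we have
\[
D\geq\tfrac12(R+1)(3-R)+\big(R^2-q-\varphi(R)\big).
\]
The right side is continuous, and it is positive on $[1,3]$ by \eqref{eq:amgm} because $p<3$. For $R\geq3$ we use
\[
q+\varphi(R)=3p^2-\frac{2p^3}R+\frac{2q}{q-1}(1-\tau)^2 .
\]
For fixed $R$, the derivative of this expression in $p$ is
\[
(1-\tau)\Big(6p-\frac{4q}{(q-1)R}-\frac{4p(1-\tau)}{(q-1)^2}\Big)\geq(1-\tau)(8.69-2.55-4.8)>0 .
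\]
So it is at most its value at $q=7$, which is $\frac13(70-56\sqrt7/R+49/R^2)$. This function is concave for $R\geq3$, and hence at most $8.69+4.28(R-3)$. Therefore
\[
D\geq0.31-0.28(R-3)+\tfrac12(R-3)^2\geq0.27 .
\]
This proves (i)--(iii) for $q\leq7$.

\subsection{The proof of Proposition~\ref{prop:test} for $7<q\leq36$}\label{sec:middle}
We begin with choices that are common to all $q>7$. Let
\[
\theta=\frac{\pi}{2\log p},\qquad z_v=\exp\big(i\theta\log K(v)\big)\in\mathbb C=\mathbb R^2,\qquad S=\tfrac14|z_u-z_v|^2=\sin^2(\theta\log r).
\]
Each vertex will receive a number $\beta\in[1,2p]$ with $\beta^2\leq B$, where $\beta=p$ at the root. We put
\[
P=1,\qquad Q=\frac{2p-\beta}q,\qquad \delta=Q-\frac1p=\frac{p-\beta}q .
\]
Then \eqref{eq:defect} becomes
\begin{equation}\label{eq:defect2}
D=B-\beta^2+c\Big(\frac{p(q-3)}2\,\delta^2-bN\Big).
\end{equation}
If $\beta=2p$, then $Q=0$ and \eqref{eq:edge} is trivial. Otherwise we will have $r\leq\beta$ for every parent. Since $1-\beta Q=(p-\beta)^2/q$, this gives $Q\leq1/r$.

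Now assume $q\leq36$ and take $N=0$. Let $\beta=\min\{\sqrt B,2p\}$ if $v$ has one parent, and $\beta=\min\{\sqrt{B-\eta_0},2p\}$ if it has several. The constant $\eta_0=\eta_0(d)\in(0,1]$ is chosen below. Properties (ii) and (iii) follow at once from \eqref{eq:defect2}.

The numbers $W=(r^2+1)/(B+1)$ add up to $1$ over the parents of $v$. By Lemma~\ref{lemm:direction} there are unit vectors $g_v$ with $\frac14|g_u-g_v|^2\geq W$ on every edge. We set $e_v=(g_v,z_v)/\sqrt2$. By AM-GM, $\sigma\geq\frac12(W+S)\geq\sqrt{WS}$. Define
\[
F(r)=\frac{\sqrt{r^2+1}}{r-1}\,\sin(\theta\log r),\qquad H(\beta)=\sqrt{\beta^2+1}\;\frac{2p-\beta}{q-2p+\beta},
\]
with $F(1)=\sqrt2\,\theta$ by continuity. Then \eqref{eq:simple} follows from
\begin{equation}\label{eq:FH}
F(r)\geq H(\beta)\sqrt{(B+1)/(\beta^2+1)} .
\end{equation}

\begin{lemm}\label{lemm:FH}
If $\sqrt7\leq p\leq6$ and $1\leq r\leq\beta\leq2p$, then $F(r)\geq H(\beta)$. The inequality is strict when $r<\beta$.
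\end{lemm}

For one parent we have $B=\beta^2$, and the lemma is \eqref{eq:FH}. For several parents we have $B=\beta^2+\eta_0$ and $2\leq r^2+1\leq\beta^2\leq4q$. On this compact set $F(r)-H(\beta)$ has a positive minimum, so \eqref{eq:FH} holds once $\eta_0$ is small. Thus it only remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{lemm:FH}]
\emph{Step 1: $F(\beta)\geq H(\beta)$.} Let $\ell=\log p$ and $\xi=\log(p/\beta)$, so that $\sin(\theta\log\beta)=\cos\theta\xi$. For $\beta\neq1,p$ the claim is equivalent to
\[
J:=2\sin^2(\theta\xi/2)\,\frac{q-2p+\beta}{(p-\beta)^2}\leq1 .
\]
For $\beta>p$ we have $\xi^2\leq(\beta-p)^2/(p\beta)$ and $q-2p+\beta\leq(p-1)\beta$. Hence $J\leq\frac12\theta^2(1-1/p)$. This bound decreases with $p$, and it is below $0.82$ at $p=\sqrt7$.

At $\beta=1$ we have $J=1$, so it suffices to show that $J$ decreases on $[1,p)$. Since $(1-t\cot t)/t^2$ is increasing, $\frac\theta2\cot\frac{\theta\xi}2\geq\frac1\xi-(1-\frac\pi4)\xi/\ell^2$ for $0<\xi\leq\ell$. Also $(e^\xi-1)^{-1}\leq\frac1\xi-\frac12+\frac\xi{12}$. Therefore
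\begin{align*}
\frac12\frac{d\log J}{d\log\beta}&=-\frac\theta2\cot\frac{\theta\xi}2+\frac1{e^\xi-1}+\frac{\beta}{2(q-2p+\beta)}\\
&\leq-\frac12+\frac\xi{12}+\Big(1-\frac\pi4\Big)\frac\xi{\ell^2}+\frac{pe^{-\xi}}{2(p-1)^2}.
\end{align*}
The last line is convex in $\xi$. At $\xi=0$ it is at most $-0.5+0.489$. At $\xi=\ell$ it is at most $-0.5+0.302+0.185$, because $0.972\leq\ell\leq1.792$. So it is negative.

\emph{Step 2: the shape of $F$.} With $t=\log r$ we have $F=\sin(\theta t)/\psi(t)$, where $\psi=\sqrt{1-\operatorname{sech}t}$. Note that $\theta t<\pi$, since $2p<q$. A computation gives
\[
\psi''+V\psi=0,\qquad V=\tfrac14\operatorname{sech}t\,(2+3\operatorname{sech}t).
\]
The function $\psi^2\,dF/dt$ vanishes at $t=0$ and has derivative $(V-\theta^2)\psi\sin\theta t$. The function $V$ strictly decreases from $5/4$. So $F$ first increases and then strictly decreases, where either phase may be absent. In the decreasing phase, $F(r)>F(\beta)\geq H(\beta)$ for $r<\beta$. If $p\leq4$, then $\theta^2>5/4$ and there is no increasing phase. So we only need $H<F(1)$ for $4\leq p\leq6$.

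\emph{Step 3: $H<\sqrt2\,\theta$ for $4\leq p\leq6$.} Put $h=1/p$ and $z=\beta/p\in[\frac16,2]$. For fixed $z$,
\[
H=\sqrt{z^2+h^2}\;\frac{2-z}{1-h(2-z)}
\]
is convex in $h\in[\frac16,\frac14]$, being a product of nonnegative increasing convex functions. The function $\sqrt2\,\theta$ is also convex in $h$ there. Its tangent line at $h=\frac16$ exceeds $1.239$ at $h=\frac16$ and $1.58$ at $h=\frac14$. So it is enough to show that $H\leq1.239$ for $p=6$, $1\leq\beta\leq12$, and that $H\leq1.58$ for $p=4$, $\frac23\leq\beta\leq8$. As $\sqrt{\beta^2+1}\leq\beta+1/(2\beta)$, these follow from
\[
(\beta-5.3805)^2+1.286\geq6/\beta,\qquad(\beta-3.21)^2+2.83\geq4/\beta .
\]
Cut the first range at $\beta=2,4,4.7$ and the second at $\beta=1,2$. On each piece, the minimum of the left side exceeds the maximum of the right side.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:test} for $q>36$}
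We keep the common choices of Section~\ref{sec:middle}, and take
\[
e_v=z_v,\qquad\beta=\min\{\max_ur_{uv},\,2p\},\qquad N=\gamma\delta^2,\qquad\gamma=0.499\,\frac{p(q-3)}{(p+1)^2}.
\]
Note that $\gamma\geq0.336p$. The last term of \eqref{eq:defect2} is a positive multiple of $\delta^2$, and $B-\beta^2\geq2$ if there are several parents. This gives (ii) and (iii).

Write $\rho=r-1$ and $h=1/p\leq\frac16$. Inequality \eqref{eq:edge} says that
\[
E:=S(1-Q)(1-Q')-\rho(Q-Q'/r)+\gamma r\delta^2+\gamma\delta'^2/r\geq0 .
\]
We prove this for $r\leq\beta<2p$, in three cases according to the value of $\zeta=\rho/(p-1)$. For $\zeta\in[0,1]$ we have
\[
S=S_p(\zeta):=\sin^2\Big(\frac\pi2\cdot\frac{\log(1-\zeta+\zeta p)}{\log p}\Big).
\]
This is nondecreasing in $p$, because $\log(1-\zeta+\zeta e^t)$ is convex in $t$ and vanishes at $t=0$.

\subsubsection*{Case $\zeta\geq1$} Here $r\geq p$. Since $Q\leq(2p-r)/q$ and $\theta<1$,
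\[
1-rQ\geq(r/p-1)^2\geq\theta^2\log^2(r/p)\geq1-S\geq(1-S)(1-Q).
\]
This is \eqref{eq:simple}.

\subsubsection*{Case $\frac15\leq\zeta\leq1$} Discard the last term of $E$. What remains is affine in $Q'$ and nonnegative at $Q'=1$, so we may put $Q'=0$. Let $\omega=(p-\beta)/(p-1)\leq1-\zeta$. After division by $1-h$, we must show that
\begin{equation}\label{eq:caseB}
(S-\zeta)(1-h\omega)-\zeta\omega+0.499(1-3h^2)\frac{1-h}{(1+h)^2}\big(\zeta+h(1-\zeta)\big)\omega^2\geq0 .
\end{equation}

Let $\theta_6=\pi/(2\log6)=0.8766\ldots$ and $R=1+5\zeta\in[2,6]$. The second derivative of $S_6$ has the sign of $2\theta_6\cos t-\sin t$, where $t=2\theta_6\log R\in[1.21,\pi]$. So $S_6$ is concave on $[\frac15,1]$. Since $S_6(\frac15)>0.3259$ and $S_6(1)=1$, we get $S\geq S_6(\zeta)\geq\zeta$. This settles \eqref{eq:caseB} for $\omega\leq0$.

Let $\omega\geq0$. We have $(1-h)/(1+h)^2\geq1/(1+4h)$, and $(\zeta+h(1-\zeta))/(1+4h)$ is nonincreasing in $h$. So the left side of \eqref{eq:caseB} is at least
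\[
\Phi=(S_6(\zeta)-\zeta)(1-\omega/6)-\zeta\omega+0.045(1+5\zeta)\omega^2 .
\]
This is concave in $\zeta$, so we only check $\zeta=\frac15$ and $\zeta=1-\omega$, for $0\leq\omega\leq0.8$. At $\zeta=\frac15$,
\[
\Phi\geq0.1259(1-\omega/6)-0.2\omega+0.09\omega^2 .
\]
The right side decreases on $[0,0.8]$ and exceeds $0.006$ at $\omega=0.8$.

For $\zeta=1-\omega$ we use
\[
\cos(\theta_6\log R)\leq0.206(6-R)=1.03\,\omega\qquad(2\leq R\leq6).
\]
To see this, note that the left side is first concave and then convex in $R$. At $R=2$ its value is below $0.821$ and its slope is below $-0.25$, which handles the concave part. Both sides vanish at $R=6$, which then handles the convex part. Thus $1-S_6\leq1.0609\,\omega^2$, and
\[
\Phi\geq\omega^2\Big(\frac56+0.045(6-5\omega)-1.0609\Big(1-\frac\omega6\Big)\Big)\geq\omega^2(0.042-0.049\,\omega)\geq0 .
\]

\subsubsection*{Case $\zeta\leq\frac15$} We may assume $\rho>0$. We first claim that
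\begin{equation}\label{eq:S0}
S\geq S_0:=\frac{2.55\,h}{(1-h)^2}\cdot\frac{\rho^2}r .
\end{equation}
With $t=\log r$, the quotient $Sr/\rho^2=\sin^2(\theta t)/(4\sinh^2(t/2))$ is decreasing. So it suffices to treat $\zeta=\frac15$, where the claim is $S_p(\frac15)\geq0.51p/(p+4)$. Both sides are nondecreasing in $p$, so this follows from the table.
\[
\begin{array}{c|ccccc}
\text{range of }p&[6,7]&[7,9]&[9,14]&[14,18]&[18,\infty)\\ \hline
S_p(1/5)\text{ is at least}&0.3259&0.3532&0.398&0.477&0.519\\
0.51p/(p+4)\text{ is at most}&0.3246&0.3531&0.397&0.418&0.51
\end{array}
\]

Since $E$ increases with $S$, we may replace $S$ by $S_0$. Substituting $Q=h+\delta$ and $Q'=h+\delta'$ gives
\[
E\geq S_0(1-h)^2-\frac{h\rho^2}r-\big(\rho+S_0(1-h)\big)\delta+\gamma r\delta^2+m\delta'+\frac{\gamma\delta'^2}r,
\]
where $m=\rho/r-S_0(1-Q)$. Let $\alpha=2.55h\rho\leq0.51$. Since $(1-h)^2\leq1-Q\leq1$, we have $0<1-1.44\alpha\leq rm/\rho\leq1-\alpha$. Also $r\geq1+2\alpha$. Completing the squares in $\delta$ and $\delta'$ yields
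\[
\frac r{\rho^2}\,E\geq1.55h-\frac1{4\gamma}\Big[\Big(1+\frac{1.2\alpha}{1+2\alpha}\Big)^2+(1-\alpha)^2\Big].
\]
The bracket is at most $2+(0.4\alpha-0.54\alpha^2)/(1+2\alpha)\leq2.08$. Since $2.08/(4\cdot0.336)<1.55$, we get $E\geq0$. The proof of Proposition~\ref{prop:test} is complete.

\subsection{The proof of Theorem~\ref{theo:main}}
Fix $o$, and set $X(v)=\sqrt{K(v)}\,x_v$ and $Y(v)=\sqrt{K(v)}\,y_v$. Expanding the squares and using \eqref{eq:K} gives the ground state identity
\[
\langle X,(L+\varepsilon)X\rangle=\sum_v\;\sum_{u\text{ parent of }v}w_{uv}K(u)\,|x_v-x_u/r_{uv}|^2+\varepsilon|x_o|^2 .
\]
The same identity holds for $Y$. By Proposition~\ref{prop:test}(i) and $\lambda_n=1$,
\[
(1+\varepsilon)\|X\|^2\geq\langle Y,LY\rangle-9\varepsilon\geq\lambda_2\|Y\|^2-\frac9n\Big(\sum_v\sqrt{K(v)}\Big)^2-9\varepsilon .
\]
We average over $o$ and apply Lemma~\ref{lemm:average} to obtain $\EE|x_v|^2\geq\lambda_2\,\EE y_v^2-O(\varepsilon)$. The same lemma and the definition of $D$ give
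\[
\frac c4\big(b\,\EE|x_v|^2-a\,\EE y_v^2\big)=\bar d-d-\EE D+O(\varepsilon).
\]
Combining the two, we arrive at
\begin{equation}\label{eq:final}
\frac c4(b\lambda_2-a)\,\EE y_v^2+\EE D+(d-\bar d)\leq O(\varepsilon).
\end{equation}
Since $y_v\geq1$, $D\geq0$ and $\bar d\leq d$, it follows that $\lambda_2\leq a/b+O(\varepsilon)$. This is \eqref{eq:main}.

\subsection{The proof of Theorem~\ref{theo:rigid}}
If $\lambda_2\to a/b$, then \eqref{eq:final} gives $\EE D\to0$ and $\bar d\to d$. Hence $\EE B\to q$. Since $1\leq B\leq D+O(1)$, an event of $\nu$-measure $o(1)$ contributes $o(1)$ to $\EE B$.

By Proposition~\ref{prop:test}(iii), we can let $\eta\to0$ so slowly that the following holds with probability $1-o(1)$: the vertex $v$ has exactly one parent, and $B$ is within $\eta$ of $q$ or of $1$. As $\EE B\to q$, the second option has probability $o(1)$.

Call the pair $(o,v)$ \emph{good} if $v$ has exactly one parent and $|B-q|\leq\eta$. Call an edge \emph{bad for $o$} if its later endpoint does not form a good pair with $o$. Let $M(uv)$ be the sum of $K_o(u)+K_o(v)$ over the roots $o$ for which the edge $uv$ is bad. Then
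\begin{equation}\label{eq:bad}
\sum_{uv}M(uv)\leq n\,\EE\big[(B+1)\mathbf 1_{\text{not good}}\big]=o(n).
\end{equation}

For adjacent $u$ and $v$, let $\kappa(u,v)$ be the sum of $K_o(v)$ over the roots $o$ for which $(o,v)$ is good with parent $u$. By reversibility, $\sum_oK_o(v)=1$. Sorting the roots according to the state of the edge $uv$ gives
\[
1=\kappa(u,v)+q\,\kappa(v,u)+O(\eta+M(uv)).
\]
The same holds with $u$ and $v$ exchanged, so $\kappa(u,v)=1/d+O(\eta+M(uv))$. On the other hand, the numbers $\sum_{u\sim v}\kappa(u,v)$ are at most $1$, and their average over $v$ is $1-o(1)$. With \eqref{eq:bad}, this gives $\sum_v|\deg v-d|=o(n)$.

Finally, consider a cycle of length at most $k$ through a vertex $v_0$. For each root $o$, the vertex of the cycle that comes last has at least two parents, so some edge of the cycle is bad for $o$. Walk along the cycle from $v_0$ to the first bad edge $uv$. Each step changes $K_o$ by a factor of at most $q+\eta\leq d$, so $K_o(v_0)\leq d^k(K_o(u)+K_o(v))$. Summing over $o$ shows that the cycle contains an edge with $M\geq1/(kd^k)$. By \eqref{eq:bad} there are only $o(n)$ such edges, and deleting them destroys every cycle of length at most $k$.

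\end{document}
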